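\documentclass[a4paper,11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Pic}{Pic}

\title{Lifts of surfaces in degenerations and the minimal genus problem for the quintic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For a smooth quintic surface in $\bP^3$, we determine the minimal genus of every homology class of non-negative square. It equals the lower bound given by the adjunction inequality.
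For a smooth surface of any degree $d\geq 5$, we prove the same formula for all classes of non-negative square outside finitely many diffeomorphism orbits of sublattices of rank two.
The minimizing surfaces are lifted from the central fibers of degenerations. Those of negative discriminant come from non-normal K3 surfaces, and the others from configurations of surfaces in a union of two components.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

The \emph{minimal genus} $g(A)$ of a second homology class $A$ of a smooth $4$-manifold is the least genus of a smoothly embedded closed connected oriented surface representing $A$.
Gauge theory gives lower bounds for it, but surfaces attaining these bounds are hard to construct, and the function $g$ is understood on few simply connected manifolds. See \cite{Law,DL,SS}.

Let $X\subset\bP^3$ be a smooth complex surface of degree $d$, let $h$ be the class of a plane section, and let $K=(d-4)h$ be the canonical class.
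We identify $L:=H_2(X,\bZ)$ with $H^2(X,\bZ)$.
For $d\geq4$, the adjunction inequality (\cite{KM,MST}, cf.~\cite{GS}) states that
\begin{align}\label{eq:adj}
2g(A)-2\geq A^2+|K\cdot A|
\end{align}
for every non-zero $A\in L$ with $A^2\geq0$.

\begin{question}\label{qu:main}
Is \eqref{eq:adj} an equality for every non-zero class of non-negative square?
\end{question}

For $d\leq4$, the minimal genera of classes of non-negative square are known.
The case $d=1$ is the Thom conjecture \cite{KM}, the quadric and the cubic are treated in \cite{Rub,LL98}, and for the quartic the answer to Question \ref{qu:main} is affirmative \cite{Law}.
Hamilton \cite{Ham} proved equality for the classes orthogonal to $K$ in the elliptic surfaces $E(n)$, and pointed out surfaces of general type as the remaining case among minimal simply connected complex surfaces.
Equality also holds for classes of connected symplectic surfaces \cite{MST,OS}, but there are K\"ahler surfaces on which the adjunction inequality is not always sharp \cite{Nak}.
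We know of no earlier answer to Question \ref{qu:main} in any degree $d\geq5$.
In this article, we answer it for $d=5$, and reduce it to finitely many lattices of rank two for each $d\geq6$.

\subsection{Minimal genera}

\begin{theorem}\label{th:quintic}
Let $X\subset\bP^3$ be a smooth quintic surface. Every non-zero class $A\in H_2(X,\bZ)$ with $A^2\geq0$ satisfies
\begin{align}\label{eq:genus}
g(A)=1+\frac{A^2+|K\cdot A|}{2}.
\end{align}
\end{theorem}

From now on we assume $d\geq5$.
For $A\in L\setminus\bZ h$, let $M_A\subset L$ be the primitive sublattice of rank two containing $h$ and $A$.
We call the determinant $\Delta(A)$ of the intersection form on $M_A$ the \emph{discriminant} of $A$.

\begin{theorem}\label{th:general}
The formula \eqref{eq:genus} holds for every non-zero $A\in L$ with $A^2\geq0$, except possibly when
\begin{align}\label{eq:range}
A\notin\bZ h,\qquad -2d\leq\Delta(A)<2d^3.
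\end{align}
The lattices $M_A$ with \eqref{eq:range} form finitely many orbits under the diffeomorphisms of $X$.
\end{theorem}

For $d\geq6$ we do not decide the classes in \eqref{eq:range}, and we do not consider classes of negative square.

The works \cite{LL98,Law,Ham} use diffeomorphisms to move a class into a standard position, and we begin in the same way.
For $d\geq5$, however, diffeomorphisms preserve $\pm h$, so that $|A\cdot h|$ and $\Delta(A)$ are invariants.
The essential difficulty is to construct surfaces in classes that are congruent to a multiple of $h$ modulo a large integer and nevertheless have small square or small degree.
We use two constructions, according to the sign of $\Delta(A)$.

\subsection{Lifts from K3 surfaces}

A surface in a $4$-manifold is always closed, oriented and smoothly embedded.
We say that a surface $\Sigma\subset X$ is \emph{sharp} if it is connected and $-\chi(\Sigma)=\Sigma^2+K\cdot\Sigma$.

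\begin{theorem}\label{th:neg}
Let $A\in L\setminus\bZ h$ satisfy $A^2\geq0$ and $A\cdot h\geq0$.
If $\Delta(A)<-2d$, or if $d=5$ and $\Delta(A)<0$, then $A$ is represented by a sharp surface.
\end{theorem}

We degenerate $X$ to an irreducible surface birational to a K3 surface.
A surface in the K3 surface lifts to a sharp surface if it has the expected genus and meets the double curve positively in matching points.
We obtain positivity from a curve that is holomorphic for a nearby complex structure.
When $d$ is odd, $h$ cannot lie in the even lattice of a K3 surface, and we realize it as a Weil divisor on a K3 surface with two nodes.
The ambient degeneration of $\bP^3$ to the cone over a quadric is a classical one (cf.~\cite{Mori}).
Related degenerations of quintics to double quadrics are studied in \cite{Hor,Rana}.

\subsection{Lifts of configurations}

\begin{theorem}\label{th:pos}
Let $A\in L\setminus\bZ h$ satisfy $A\cdot h\geq0$.
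If $\Delta(A)\geq2d^3$, or if $d=5$ and $\Delta(A)\geq0$, then $A$ is represented by a sharp surface.
\end{theorem}

By the Hodge index theorem, these classes are not algebraic on any smooth surface of degree $d$.
We write them as non-negative combinations of complex curves, a rim torus and a vanishing sphere.
Rim tori and vanishing spheres were used for elliptic surfaces in \cite{Ham}, and our way of adding rim tori is a variant of the circle sum of \cite{LL07}.

\subsection{Organization of this article}

Section \ref{sc:prel} collects facts on monodromy, K3 surfaces and degenerations.
Theorems \ref{th:neg} and \ref{th:pos} are proved in Sections \ref{sc:neg} and \ref{sc:pos}, which are independent of each other.
Section \ref{sc:end} deduces Theorems \ref{th:quintic} and \ref{th:general}.

\section{Preliminaries}\label{sc:prel}

\subsection{Monodromy}

The lattice $L$ is unimodular, $h$ is primitive, and $\xi^2\equiv d\,(\xi\cdot h)\pmod 2$ for all $\xi\in L$.

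\begin{theorem}[\cite{Bea}]\label{th:beauville}
Every isometry of $L$ that fixes $h$ and preserves the orientation of maximal positive definite subspaces is a monodromy transformation of the family of smooth surfaces of degree $d$.
In particular, it is induced by an orientation-preserving diffeomorphism.
\end{theorem}

\begin{lemma}\label{lm:orbit}
Let $B,B'\in L$ have primitive images in $L/\bZ h$.
If $B^2=B'^2$ and $B\cdot h=B'\cdot h$, then some orientation-preserving diffeomorphism of $X$ fixes $h$ and sends $B$ to $B'$.
\end{lemma}
\begin{proof}
The lattice $L_0:=h^\perp$ is even, has cyclic discriminant group, and has at least eight positive and eight negative directions.
It therefore splits off two hyperbolic planes \cite[Corollary 1.13.5]{Nik}.
Orthogonal projection identifies $L/\bZ h$ with $L_0^\ast$, and the class of $B$ in $L_0^\ast/L_0$ is determined by $B\cdot h$.
By Eichler's criterion \cite[Proposition 3.3]{GHS}, two primitive vectors of $L_0^\ast$ with the same square and the same class in $L_0^\ast/L_0$ are related by a product of Eichler transvections.
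These extend to unipotent isometries of $L$ fixing $h$, to which Theorem \ref{th:beauville} applies.
\end{proof}

Notice that $B'$ is primitive modulo $h$ as soon as some class orthogonal to $h$ has product $1$ with $B'$.

\subsection{K3 surfaces}

A \emph{root} is a vector of square $-2$.
We use the following standard facts \cite{SD,Mor,Huy}.
\begin{enumerate}
\item[(K1)] Every even lattice of signature $(1,\rho-1)$ with $\rho\leq10$ is the Picard lattice of a K3 surface.
Any real vector of positive square that is orthogonal to no root can be assumed ample.
\item[(K2)] If $0\neq\gamma\in\Pic S$ and $\gamma^2\geq-2$, then exactly one of $\pm\gamma$ is effective.
An effective class of non-negative square is nef if it is non-negative on all smooth rational curves.
\item[(K3)] A nef class $\alpha$ with $\alpha^2>0$ is base point free, with smooth connected general member, unless $\alpha\cdot\gamma=1$ for an isotropic $\gamma\in\Pic S$.
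A primitive ample class $\alpha$ with $\alpha^2\geq4$ is very ample unless $\alpha\cdot\gamma\in\{1,2\}$ for an isotropic $\gamma\in\Pic S$.
\item[(K4)] A non-zero effective nef class of square zero is a multiple of the fiber class of an elliptic fibration.
This also holds for non-projective K3 surfaces.
\end{enumerate}

\subsection{Normal crossing degenerations}\label{sc:nc}

Let $t\colon\cX\to\bD$ be a proper flat family of complex surfaces over a disc, with $X_t$ smooth for $t\neq0$.
Let $X_0^\circ\subset X_0$ be an open set along which $\cX$ is smooth and has local coordinates with $t=u$ or $t=uu'$.
Let $S^\circ$ be its normalization, $D^\circ\subset S^\circ$ the preimage of the double curve, and $\iota$ the free involution of $D^\circ$ exchanging the branches.

Replace $D^\circ$ by its normal circle bundle, and identify the circles over $p$ and $\iota(p)$ by the rule $\arg u+\arg u'=0$.
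This produces an oriented $4$-manifold $W$.
For small $t>0$, every compact subset of $W$ embeds into $X_t$ by a perturbation of the natural map $W\to X_0$ (cf.~\cite{Cle}).
The embedding can be chosen compatible with a given divisor of $\cX$ that is transverse to the strata.
If $X_0^\circ=X_0$, then $W\cong X_t$.

A $2$-cycle in $S^\circ$ is \emph{matched} if near $D^\circ$ it is an integral combination of normal discs, with equal coefficients at $p$ and $\iota(p)$.
Replacing each pair of discs by an annulus gives a cycle in $X_t$, which we call its \emph{lift}.
The union of small normal circles over a loop in $D^\circ$ is called a \emph{rim torus}.

\subsection{Smoothing configurations}

The next lemma is a differentiable form of the usual smoothing of a curve with multiple components (cf.~\cite{Win}).
For one component, it is a lemma of Kronheimer and Mrowka (see \cite[Section 3]{Ham}).

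\begin{lemma}\label{lm:smoothing}
Let $C_1,\dots,C_r\subset X$ be sharp surfaces with connected union, meeting transversely and positively without triple points.
Let $A=\sum c_iC_i$ with $c_i>0$.
If $A^2>0$ and $A\cdot C_i\geq0$ for all $i$, then $A$ is represented by a sharp surface.
\end{lemma}
\begin{proof}
On a plumbing neighborhood of $\bigcup C_i$, the smooth complex line bundle with first Chern class $A$ has a section $s$ of the form $u^{c_i}$ along $C_i$ and $u^{c_i}w^{c_j}$ near $C_i\cap C_j$.
Here $u,w$ are normal coordinates.
The bundle has degree $A\cdot C_i\geq0$ on $C_i$.
Hence it has a section $s'$ over $\bigcup C_i$ that is a non-zero constant near each crossing and has exactly $A\cdot C_i$ zeros on $C_i$, all simple and positive.
Extend $s'$ constantly in the normal directions, and set $\Sigma:=\{s=\eta s'\}$ for small $\eta>0$.

Near the crossings, $\Sigma$ is a union of annuli.
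Let $n_i$ be the number of crossings on $C_i$.
Over the complement in $C_i$ of $n_i$ discs, $\Sigma$ is a smooth cyclic cover of degree $c_i$, totally ramified over the zeros of $s'$.
Since $\sum c_in_i=\sum(A\cdot C_i-c_iC_i^2)$, we obtain
\begin{align}
-\chi(\Sigma)=\sum_i\bigl(c_i(n_i-\chi(C_i))+(c_i-1)A\cdot C_i\bigr)
=A^2+\sum_ic_i\bigl(-\chi(C_i)-C_i^2\bigr)=A^2+K\cdot A.
\end{align}
Some $A\cdot C_i$ is positive, and the cover over this $C_i$ is connected.
Every component of the cover over any $C_j$ is joined by annuli to the cover over each neighbor of $C_j$.
Thus $\Sigma$ is connected.
\end{proof}

\section{Proof of Theorem \ref{th:neg}}\label{sc:neg}

Write $M:=M_A=\bZ h\oplus\bZ B$ and $A=ah+mB$, and set $b:=B\cdot h$, $k:=A\cdot h$, $\Delta:=\Delta(A)$.
The lattice $M$ has signature $(1,1)$, so $k>0$.
When $d$ is odd, we choose $B$ with $b$ even.
Then $B^2$ is even for every $d$.

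When $d$ is even, set $M':=M$, $N:=0$ and $\epsilon:=0$.
When $d$ is odd, adjoin two roots $N_1,N_2$ orthogonal to each other and to $M$, and set
\begin{align}\label{eq:M'}
M':=\left\{\xi-\tfrac12(n_1N_1+n_2N_2)\ \middle|\ \xi\in M,\ n_1\equiv n_2\equiv\xi^2\pmod2\right\}.
\end{align}
In this case, let $N:=N_1+N_2$, and let $\epsilon\in\{0,1\}$ be the parity of $a$, which is also that of $A^2$.
In both cases $M'$ is an even lattice containing
\begin{align}
H:=h-\tfrac12N,\qquad\alpha:=A-\tfrac{\epsilon}{2}N,
\end{align}
and $\alpha^2=A^2-\epsilon\geq0$.
For an element $\gamma$ written as in \eqref{eq:M'}, the integer $\bar n:=(n_1+n_2)/2$ satisfies
\begin{align}\label{eq:nbar}
\bar n^2\leq\tfrac12(n_1^2+n_2^2)=\xi^2-\gamma^2.
\end{align}

\subsection{Surfaces meeting a given curve positively}

\begin{lemma}\label{lm:positive}
Let $S$ be a projective K3 surface with a primitive embedding $M'\subset\Pic S$, such that $H$ is nef and, for odd $d$, the $N_i$ are smooth rational curves.
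There is a curve $\Sigma_0\subset S$ with the following property.
For every reduced curve $D\subset S$ with no component in $\Sigma_0\cup N$, the class $\alpha$ is represented by a connected surface $\Sigma$ with $-\chi(\Sigma)=\alpha^2$ that meets $D\cup N$ transversely and positively at smooth points.
\end{lemma}
\begin{proof}
Consider the local universal family $\{S_s\}$ of deformations of $S=S_0$ on which $\alpha$ and the $N_i$ remain of type $(1,1)$.
The curves $N_i$ persist.
Write $A=cA_0$ with $c>0$ and $A_0$ primitive in $M$.
For very general $s$, the lattice $\Pic S_s$ consists of the elements of $M'$ with $\xi=jA_0$, $j\in\bZ$.
By (K2) and continuity of K\"ahler classes, such an element of square $\geq-2$ is effective on $S_s$ if and only if it is effective on $S$.
Since $h$ is nef on $S$, the class $\alpha$ is effective on $S_s$, and effective roots and isotropic classes have $j\geq0$.
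The only ones with $j=0$ are the $N_i$ and $0$.

We claim that $|\alpha|$ is base point free on $S_s$.
If $d$ is even or $A^2=0$, this is immediate from (K3) and (K4).
Otherwise $q:=A_0^2\geq1$, and $\alpha\cdot\gamma=cjq-\epsilon\bar n$.
For a root with $j\geq1$, \eqref{eq:nbar} gives $\bar n^2\leq j^2q+2<(jq+1)^2$.
Hence $\alpha$ is nef, which proves the claim if $\alpha^2=0$.
For an isotropic $\gamma$ with $j\geq1$, we get $\alpha\cdot\gamma\geq cq-\epsilon\sqrt q$.
If $\alpha^2>0$, this exceeds $1$, because $cq\geq2$ for $\epsilon=0$ and $cq\geq3$ for $\epsilon=1$.
The claim follows from (K3).

Choose very general parameters $s\to0$ and divisors $\Sigma_s\in|\alpha|$ on $S_s$.
After normalizing their defining sections and passing to a subsequence, they converge to a divisor on $S$ by Montel's theorem.
Let $\Sigma_0$ be its support.

Given $D$, the set $D\cap\Sigma_0$ is finite.
By patching local holomorphic vector fields tangent to the deformations of $N$, we obtain a smooth trivialization $\phi_s\colon S\to S_s$ that preserves $N$ and is holomorphic on a fixed neighborhood $U$ of $D\cap\Sigma_0$.
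For small $s$ in the sequence, $\phi_s^{-1}(\Sigma_s)\cap D\subset U$.
Perturb $\Sigma_s$ to a general member of $|\alpha|$.
Then $\Sigma:=\phi_s^{-1}(\Sigma_s)$ is smooth and meets $D\cup N$ transversely at smooth points.
The intersections are positive, since each of them is an intersection of complex curves in $U$ or in $S_s$.
If $\alpha^2>0$, then $\Sigma$ is connected.
If $\alpha^2=0$, it is a union of parallel tori, and we replace it by a connected unramified cover of one of them, embedded $C^1$-close to that torus.
\end{proof}

\subsection{Non-normal K3 surfaces of even degree}\label{sc:even}

Suppose that $d$ is even and $\Delta<-2d$.
Every $\xi\in M\setminus\bZ h$ satisfies
\begin{align}
\xi^2\leq\frac{(\xi\cdot h)^2+\Delta}{d}<\frac{(\xi\cdot h)^2}{d}-2.
\end{align}
By (K1) and (K3), there is a K3 surface $S$ with $\Pic S=M$ on which $h$ is very ample.
Let $\pi\colon S\to X_0=\{G=0\}\subset\bP^3$ be a general projection.
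By the general projection theorem and Franchetta's theorem, $X_0$ has only an irreducible ordinary double curve with finitely many triple points and pinch points (see \cite[Section 2]{CF}).
The preimage $D\subset S$ of the double curve has class $(d-4)h$ by adjunction.
There are $6d-24>0$ pinch points, over which the double cover $D\to\pi(D)$ is smooth and ramified.
Thus $D$ is irreducible.

The center of projection has codimension four, so it misses the cone over $S$ from a prescribed point of $S$.
Hence $D$ can be assumed not to lie in a prescribed curve.
We set $\cX:=\{G+t\Psi=0\}$, with $\Psi$ a general form of degree $d$.

\subsection{Non-normal K3 surfaces of odd degree}\label{sc:odd}

Suppose that $d=2e+1$.
Let $P$ be the lattice with basis $F_1,F_2,N_1,N_2$, where
\begin{align}
F_i^2=0,\qquad F_1\cdot F_2=e,\qquad F_i\cdot N_j=\delta_{ij}.
\end{align}
We identify $H$ with $F_1+F_2$, so that $h\cdot F_i=d/2$.
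Let $P'$ be obtained by adjoining $B$, with $B\cdot F_i=b/2$ and $B\cdot N_i=0$.
The vector $B-(b/d)h$ is orthogonal to $P$ and has square $\Delta/d$.
The even lattices $P,P'$ have signatures $(1,3),(1,4)$, and $M'$ is primitive in $P'$.

\begin{lemma}\label{lm:pencils}
There is a K3 surface with Picard lattice $P$ on which $H$ is ample, the $N_i$ are smooth rational curves, and the $F_i$ are fibers of elliptic fibrations.
The same holds for $P'$ if $\Delta<-2d$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a root, and let $\gamma'$ be its component orthogonal to $F_1,F_2$. Then
\begin{align}
-2=\tfrac2e(\gamma\cdot F_1)(\gamma\cdot F_2)+\gamma'^2.
\end{align}
If $\gamma\notin P$, then $\gamma'^2\leq\Delta/d<-2$.
If $\gamma\in P$, its coefficients $\beta_1,\beta_2$ of $N_1,N_2$ are not both zero since $e\geq2$, and $\gamma'^2=-2(\beta_1^2+\beta_2^2+\beta_1\beta_2/e)$.
This is less than $-2$ unless $\beta_1^2+\beta_2^2=1$.
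In the latter case, one of the $\gamma\cdot F_i$ is $\pm1$ modulo $e$ and the other is zero.
Thus $\gamma\cdot F_1$ and $\gamma\cdot F_2$ never have opposite signs and are never both zero.
By (K1), we may take $H$ ample.
Then the $F_i$ are nef by (K2), and the $N_i$ are irreducible since $H\cdot N_i=1$.
\end{proof}

Let $S$ be as in the lemma.
The two fibrations give a finite map $f\colon S\to Q=\{q(x)=0\}\subset\bP^3$ of degree $e$ onto a smooth quadric.
It maps $N_1,N_2$ isomorphically onto two lines meeting at a point $o$.
Consider the cone $Z:=\{q(x)=0\}\subset\bP(1,1,1,1,2)$.
We regard $y\in H^0(2H+N)$ as a section of $2H$ with poles along $N$, and obtain a map $\pi:=(f,y)$ from $S$ to $Z$.

\begin{lemma}\label{lm:cone}
For general $y$, the following statements hold:
\begin{enumerate}
\item The map $\pi$ is a morphism, the preimage of the vertex is $N$, and $\pi$ is birational onto a surface $X_0\subset Z$ defined by a form $G(x,y)$ of degree $d$.
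\item Outside finitely many points, the singularities of $X_0$ are transverse crossings of two smooth branches.
The closure $D$ of the preimage of the double curve in $S\setminus N$ has class $(d-4)h-\frac12N$, and has no component in a prescribed curve.
\item If $d=5$, then $D$ is smooth and connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $H^1(2H)=0$ and $2H+N$ is trivial on $N$, a general $y$ has no zero on $N$.
Hence $\pi$ lifts to a finite morphism $\tilde\pi$ to the blow-up $\tilde Z$ of the vertex, which is a $\bP^1$-bundle over $Q$.
The exceptional section $Z_\infty$ pulls back to $N$.
In particular, at a general point of $N$ the map $\tilde\pi$ is an immersion and identifies that point with no other.

A scheme-theoretic fiber $\Phi$ of $f$ has the resolution
\begin{align}
0\to\cO(H)\to\cO(H+F_1)\oplus\cO(H+F_2)\to\mathcal I_\Phi(2H)\to0.
\end{align}
Kodaira vanishing shows that $H^0(2H)\to H^0(\cO_\Phi)$ is surjective.
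We can therefore prescribe $y$ on $\Phi\setminus N$.
Consequently, at a general point of a prescribed curve, a general $\tilde\pi$ is again an immersion and identifies the point with no other.
Failure to be an immersion is one condition on $y$ at a general point of the ramification curve of $f$, and identifying three points of a fiber is two conditions.
Both thus occur at only finitely many points.
On the surface of pairs $p\neq p'$ in $S\setminus N$ with $f(p)=f(p')$, the equations $y(p)=y(p')$ form a base point free linear system.
By Bertini's theorem, each component of a general member is generically reduced and does not lie over the branch curve of $f$.
This proves generic transversality of the two branches.

Set $\Xi:=2H+Z_\infty$ on $\tilde Z$. It is trivial on $Z_\infty$, and $K_{\tilde Z}=-2\Xi$.
The surface $\tilde\pi(S)$ has degree $e$ over $Q$ and cuts $Z_\infty$ in the two lines.
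Its class is therefore $e\Xi+H$, and its equation has degree $2e+1$.
By adjunction, the conductor $D$ has class $(e-2)\Xi+H=(d-4)h-\frac12N$.
This proves (1) and (2).

Let $e=2$. Let $\tau$ be the covering involution of $f$, and let $\zeta\in H^0(2H)$ define the ramification curve.
The point $o$ has two preimages, one on each $N_i$, and $\zeta$ takes opposite non-zero values at them.
A linear form $x_0$ defining the two lines has divisor $N+\tau N$ on $S$.
The products $x_0y$ are exactly the sections $g_3+g_1\zeta$ of $3H$ vanishing on $\tau N$, where $g_i$ is a form of degree $i$.
Given $g_1$, this condition determines $g_3$ on both lines, and the two values at $o$ agree if and only if $g_1(o)=0$.
Thus $g_1$ is a general linear form vanishing at $o$.
The curve $f^{-1}(g_1=0)$ is smooth and connected, since $f$ is \'etale over $o$.
It lies in $D$ and has the same class, so it equals $D$.
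\end{proof}

We set
\begin{align}
\cX:=\{q(x)=ty,\ G(x,y)+t\Psi(x)=0\}\subset\bP(1,1,1,1,2)\times\bD,
\end{align}
with $\Psi$ a general form of degree $d$.
For small $t\neq0$, eliminating $y$ identifies $X_t$ with a smooth surface of degree $d$ in $\bP^3$.

\subsection{Choice of the degeneration}

\begin{proposition}\label{pr:model}
Under the assumptions of Theorem \ref{th:neg}, there are a map $\pi\colon S\to X_0$ as in Section \ref{sc:even} or \ref{sc:odd}, and an embedding $M'\subset H^2(S,\bZ)$ respecting $H$ and the $N_i$, with the following properties:
\begin{enumerate}
\item There is a surface $\Sigma$ as in Lemma \ref{lm:positive} for the curve $D$.
\item Every component $D_j$ of $D$ satisfies $B\cdot D_j=(b/d)\,h\cdot D_j$, and $2h\cdot D_j$ is a positive multiple of $d$.
\item There is $B^\ast\in H^2(S,\bZ)$ with $B^\ast\cdot B=1$ that is orthogonal to $H$ and to all $N_i,D_j$.
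\end{enumerate}
\end{proposition}
\begin{proof}
In each case below, (3) holds because $H^2(S,\bZ)$ is unimodular and contains $M'$ or $P'$ primitively.
For even $d$, we choose $\pi$ after the curve $\Sigma_0$ of Lemma \ref{lm:positive}. Then (1) and (2) are clear.

Let $d$ be odd and $\Delta<-2d$.
We start with $\Pic S=P'$, choose $y$ after $\Sigma_0$, and obtain $\Sigma$.
We may assume that $\Sigma$ meets $D$ only over transverse double points.
Now deform $(S,y)$ slightly to a general pair with $\Pic S=P$.
This is possible because $F_1$, $F_2$ and $2H+N$ have no higher cohomology.
Being an embedding and having a transverse double curve are stable local properties of $\tilde\pi$, so (1) persists.
Since now $D_j\in P$ and $D_j\neq N_i$, we also have (2).

Finally, let $d=5$ with $\Delta<0$ arbitrary.
Take a K3 surface $S_0$ with Picard lattice $M'$ on which a small generic perturbation of $h-\eta N$, $0<\eta\ll1$, is ample.
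Then $h$ is nef and the $N_i$ are effective.
The roots orthogonal to $h$ are $\pm N_i$ and possibly one pair of roots of $M$.
They are mutually orthogonal up to sign, so the $N_i$ are irreducible.
For a root with $l:=\xi\cdot h\geq1$, \eqref{eq:nbar} gives $\bar n^2\leq l^2/5+2<(l+1)^2$.
Hence $H$ is nef.
An isotropic class with $l-\bar n=1$ would have $|\bar n|\leq|l|/\sqrt5$, and so $l=1$.
Then $\xi^2$ would be odd with $0\leq\xi^2\leq1/5$, which is impossible.
Thus $|H|$ is base point free, and Lemma \ref{lm:positive} applies to a general $D_0\in|H|$.

Let $(S,D)$ be given by Lemma \ref{lm:cone} with $\Pic S=P$, so that $D\in|H|$ is smooth.
Both $(S_0,D_0,N_1,N_2)$ and $(S,D,N_1,N_2)$ deform to quadruples with Picard lattice $\langle H,N_1,N_2\rangle$.
A root or a non-zero isotropic vector $\gamma\neq\pm N_i$ of this lattice has $\xi=jh$ with $j\neq0$, and so $|H\cdot\gamma|\geq5|j|-\sqrt{5j^2+2}>2$.
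By (K3), each deformed quadruple is a smooth quartic with a smooth plane section and two skew lines.
Such quadruples form a connected family.
The two original quadruples are therefore diffeomorphic, and we transport $M'$ and $\Sigma$ to $S$.
Property (2) holds since $D$ is irreducible of class $H$.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:neg}}

Since $\Psi$ is general, $\cX$ has the local form $t=uu'$ along the image of a cofinite subset $D^\circ\subset D\setminus N$.
We apply Section \ref{sc:nc} to $S^\circ:=(S\setminus(D\cup N))\cup D^\circ$, and identify $X_t$ with $X$.
Let $\cR\subset L$ be the subgroup generated by rim tori.
Let $\Lambda\subset H_2(S,\bZ)$ consist of the classes $\xi$ orthogonal to the $N_i$ such that $\xi\cdot D_j=\xi\cdot\iota D_j$ for all $j$, and $\xi\cdot D_j$ is even whenever $\iota D_j=D_j$.

\begin{lemma}\label{lm:lift}
The group $\Lambda$ is the group of classes of matched cycles.
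Lifting defines a homomorphism $\Lambda\to L/\cR$, and lifts of matched cycles have the same intersection numbers as the cycles.
\end{lemma}
\begin{proof}
The map $H_2(S^\circ)\to H_2(S)$ is injective with image the orthogonal complement of the $N_i$.
Intersection points of a cycle with $D^\circ$ can be moved along the connected curves $D_j\cap D^\circ$, and opposite ones can be cancelled.
This proves the first statement.

If a matched cycle is null-homologous, we can cancel its intersection points in matched pairs without changing the class of its lift.
The resulting cycle lies in $S^\circ\setminus D^\circ$, and is homologous there to a sum of rim tori by the Gysin sequence
\begin{align}
H_1(D^\circ)\to H_2(S^\circ\setminus D^\circ)\to H_2(S^\circ).
\end{align}
Finally, two matched cycles can be moved so that they do not meet on $D^\circ$. Their lifts then have the same intersection points.
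\end{proof}

For even $d$, we have $\Lambda=H_2(S,\bZ)$ because $D$ is irreducible of class $(d-4)h$, and a plane section shows that $h$ lifts to $h$.
For odd $d$, a general section of $\cO(2)$ shows that $2h\in\Lambda$ and that it lifts to $2h$.
We also have $B\in\Lambda$, since $B\cdot D_j$ is the product of the integers $b/2$ and $(2h\cdot D_j)/d$.
In both cases
\begin{align}\label{eq:inLambda}
\alpha-\epsilon H=(a-\epsilon)h+mB\in\Lambda.
\end{align}

Let $H_t\subset X_t$ be the section by a general linear form in $x$, and let $H_S\in|H|$ be the corresponding curve on $S$.
The set $H_S\cap D$ is an $\iota$-invariant subset of $D^\circ$.
By \eqref{eq:inLambda} and positivity, an isotopy preserving $D\cup N$ makes $\Sigma$ a union of normal discs near $D$, centered at an $\iota$-invariant subset of $D^\circ$.
If $\epsilon=0$, then $\Sigma$ misses $N$, and we let $\tilde\Sigma$ be its lift.
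If $\epsilon=1$, then $\Sigma$ and $H_S$ meet each $N_i$ once, and we arrange that they coincide near $N$.
We then define $\tilde\Sigma$ to be $H_t$ near the vertex and the lift of $\Sigma$ elsewhere.
In either case $\tilde\Sigma$ is a connected surface in $X$.

We have $\alpha^2+\alpha\cdot D=A^2+(d-4)k-2\epsilon$.
For $\epsilon=0$, this equals $-\chi(\tilde\Sigma)$.
For $\epsilon=1$, the parts near the vertex cancel in
\begin{align}
\chi(H_t)-\chi(\tilde\Sigma)=(\alpha^2+\alpha\cdot D)-(H^2+H\cdot D)=A^2+(d-4)k-d(d-3),
\end{align}
and $-\chi(H_t)=d(d-3)$.
Thus $-\chi(\tilde\Sigma)=A^2+(d-4)k$ in both cases.

Fix a lift $B'\in L$ of $B$.
By Lemma \ref{lm:lift} and \eqref{eq:inLambda}, we have $[\tilde\Sigma]\equiv ah+mB'$ modulo $\cR$.
We claim that $\Sigma$ meets every $D_j$.
For odd $d$ we have $N\cdot D_j\leq N\cdot D=2$, so Proposition \ref{pr:model}(2) gives, for every $d$,
\begin{align}
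\alpha\cdot D_j=\frac kd\,h\cdot D_j-\frac\epsilon2N\cdot D_j\geq\frac k2-\epsilon.
\end{align}
This is positive, because $k^2>dA^2\geq5$ when $\epsilon=1$.
Pushing one point of $\Sigma\cap D_j$ around a loop in $D_j\cap D^\circ$ that avoids the other points is an isotopy of $\Sigma$.
It changes $[\tilde\Sigma]$ by the rim torus over that loop.
We can therefore arrange that $[\tilde\Sigma]=ah+mB'$ exactly.

By Lemma \ref{lm:lift}, we have $B'^2=B^2$ and $B'\cdot h=b$, so $\tilde\Sigma$ is sharp.
A lift of $B^\ast$ shows that $B'$ is primitive modulo $h$.
Lemma \ref{lm:orbit} now carries $\tilde\Sigma$ to a sharp surface in the class $A$.
This proves Theorem \ref{th:neg}.

\section{Proof of Theorem \ref{th:pos}}\label{sc:pos}

\subsection{Two degenerations}

We consider the two sets of parameters
\begin{align}\label{eq:param}
\text{(I)}\quad(n,\nu,\mu)=(d(d-1),\,d-1,\,1),\qquad\qquad
\text{(II)}\quad d=5,\quad(n,\nu,\mu)=(5,2,2).
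\end{align}
Both satisfy $1+\mu\nu=d$, $\mu n=d\nu$ and $1-\nu^2/n=1/d$.
We will construct degenerations with smooth total space $\cX$, whose central fiber is a union of two smooth surfaces $R,S'$ meeting transversely along a connected curve $C$, with the following properties:
\begin{enumerate}
\item[(D1)] The surface $R$ is obtained from a smooth surface $S\supset C$ by blowing up a point $p\in C$ successively $n$ times on the strict transforms of $C$.
There is a smooth connected curve $\ell\subset S$ with $\ell^2=1$, $C\sim\nu\ell$ and $\ell\cap C=\{p\}$.
\item[(D2)] There is a line bundle $\cH$ on $\cX$ such that $\cH|_R$ is the pull-back of $\cO(\ell)$ and $\cH(\mu S')|_{S'}$ is trivial.
Some divisor $H_0$ of $\cH|_{X_0}$ consists of one smooth connected curve in each component, is transverse to $C$ and $\ell$, and misses the exceptional curves.
\item[(D3)] There is a ball in $\cX$, disjoint from $H_0$, $\ell$ and the exceptional curves, with coordinates $(z_1,z_2,U)$ in which
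\begin{align}
t=UU'\cdot(\text{unit}),\qquad U':=z_1z_2-\eta-U,
\end{align}
for a small $\eta>0$.
The circle $\Gamma:=\{z_2=\bar z_1,\ |z_1|^2=\eta\}$ does not separate $C$.
\end{enumerate}

Let $e_1,\dots,e_n$ be the total exceptional classes of $R$.
The classes
\begin{align}
E:=\ell-e_1-\dots-e_\nu,\qquad\delta_i:=e_i-e_{i+1}\quad(1\leq i<n)
\end{align}
are smooth curves in $R\setminus C$, and hence give surfaces in $X_t$.
The $\delta_i$ form a chain, and $E$ meets this chain once, on $\delta_\nu$.
For integers with $\sum m_i=l\nu$, we write
\begin{align}\label{eq:ci}
[l;m_1,\dots,m_n]:=l\ell-\sum m_ie_i=lE+\sum c_i\delta_i,\qquad c_i:=l\min(i,\nu)-(m_1+\dots+m_i).
\end{align}
The divisor $[d;\mu,\dots,\mu]$ is supported in $R\setminus C$, and its line bundle has the same restrictions to $R$ and $S'$ as $\cH(\mu S')$.
Since $C$ is connected, the two line bundles agree on $X_0$. Therefore
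\begin{align}\label{eq:h}
c_1(\cH|_{X_t})=[d;\mu,\dots,\mu].
\end{align}

\begin{lemma}\label{lm:deg}
In both cases of \eqref{eq:param}, there is a degeneration satisfying \textup{(D1)--(D3)} such that $X_t$ is deformation equivalent to $X$, with $c_1(\cH|_{X_t})$ corresponding to $h$.
\end{lemma}
\begin{proof}
(I) In the affine chart $x_0=1$ of $\bP^3$, set
\begin{align}
G:=x_1x_2+x_1^{d-1}+x_2^{d-2}-\eta-(x_3+x_3^{d-1}),
\end{align}
and denote its homogenization by the same letter.
For general small $\eta$, the surface $S':=\{G=0\}$ is smooth and meets $S:=\{x_3=0\}$ transversely along a smooth curve $C$.
The line $\ell:=\{x_0=x_3=0\}$ meets $C$ only at $p=(0:0:1:0)$.
For $\eta=0$, the curve $C$ has a single node and is irreducible, so its vanishing cycle does not separate $C$.

The family $x_3G=tx_0^d$ has smooth total space and smooth general fiber away from $p$.
Since $x_0^d$ vanishes to order $n$ on $C$ at $p$, the Morse lemma with parameters puts the family in the form $uu'=tw^n$ there, with $S=\{u=t=0\}$.
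Blow up $S$.
In the chart $t=u\tau$ the total space is smooth, and in the chart $u=tv$ it is the trivial family $vu'=w^n$, which we resolve minimally.
This replaces $S$ by $R$ and leaves $S'$ unchanged.
The general fiber is the minimal resolution of a surface of degree $d$ with one $A_{n-1}$ point, and is a deformation of $X$ by simultaneous resolution \cite{Bri}.
We take $\cH=\cO(1)$, a general plane section $H_0$ missing a ball around the origin, and $U=x_3+x_3^{d-1}$.

(II) Set $\varphi(x):=x^5+x^2+\eta$ with $\eta$ small and general, and consider the smooth surfaces
\begin{align}
S&:=\{z^2=y^3+(x_1^4+x_0^4)y+x_0^6\,\varphi(x_1/x_0)\}\subset\bP(1,1,2,3),\\
S'&:=\{z^2=v_1^{10}+v_0^9v_1+v_0^{10}\varphi(x/v_0^2)\}\subset\bP(1,1,2,5).
\end{align}
The first is a del Pezzo surface of degree one.
The second has $K_{S'}=\cO(1)$, $K_{S'}^2=1$, $p_g=2$ and $q=0$.
The genus two curve $C\colon z^2=\varphi(x)$ is the divisor $\{y=0\}$ of $S$ and the divisor $\{v_1=0\}$ of $S'$.
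The smooth anticanonical curve $\ell:=\{x_0=0\}\subset S$ meets $C$ only at its point at infinity $p$.

The pencil $u=y/x_0^2$ on $S$ is resolved by four blow-ups at $p$ along $C$, and the pencil $u'=v_1/v_0$ on $S'$ by one blow-up at $p$.
The union of the two resulting fibrations is the central fiber of the family
\begin{align}\label{eq:genus2}
z^2=\varphi(x)+(x^4+1)u+u^3+u'+u'^{10},\qquad uu'=t,
\end{align}
which we compactify as follows.
For finite $u,u'$, we add one smooth point at infinity to each curve.
Near $u=\infty$, replacing $\varphi$ by $\varphi+u'+u'^{10}$ gives a smooth family of blown-up del Pezzo surfaces with parameter $u'$.
We take the hypersurface $u'=t/u$ in it, which is smooth for small $t$.
We proceed symmetrically near $u'=\infty$.
Finally, we flop the exceptional curve of $S'$, which has normal bundle $\cO(-1)^{\oplus2}$.
This contracts it in $S'$ and performs the fifth blow-up of $S$.

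We take $\cH=\omega_\cX$.
Its restrictions are $K_R+C=\ell$ and $K_{S'}+C=2C$, so (D2) holds with $H_0=\{x=\text{const}\}$.
Property (D3) holds with $U=(x^4+1)u+u^3$ and $U'=u'+u'^{10}$.

On $X_t$, the curves $E,\delta_1,\delta_2,\delta_3$ are the components of the fiber over $u=\infty$, and $\delta_4$ is the section at infinity.
By \eqref{eq:h}, the canonical class is $5E+3\delta_1+6\delta_2+4\delta_3+2\delta_4$.
It has degree $1$ on $E$ and $0$ on each $\delta_i$, so it is nef of square $5$.
Moreover, $H^1(\cO_{X_0})=0$ and $\chi(\cO_{X_0})=1+3+1=5$.
Thus $X_t$ is a minimal surface with $p_g=4$, $q=0$ and $K^2=5$.
By Horikawa's theorem \cite{Hor}, every such surface is deformation equivalent to a smooth quintic.
\end{proof}

\subsection{The configuration}

We identify $X_t$ with $X$.
The surfaces $E$ and $\delta_i$ are sharp by adjunction, and so is the lift $H$ of $H_0$, which represents $h$.

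The discs $\{z_2=\bar z_1,\ |z_1|^2\leq\eta\}$ in the two components are Lefschetz thimbles bounded by $\Gamma$.
On their interiors, the non-vanishing one of $U,U'$ is real and negative.
The unit in (D3) has winding number zero along $\Gamma$, so the discs define homotopic sections of the circle bundle over $\Gamma$.
They join to a sphere $\sigma\subset X$, and $\sigma^2=-2$ since each thimble has relative self-intersection $-1$.
It misses $H$, so it is sharp. It also misses $E$ and the $\delta_i$.

Choose coordinates $(w,u)$ on $S$ at $p$ with $C=\{u=0\}$ and $\ell=\{u=w^\nu\}$.
Extend the rotation of $u$ to the fiberwise circle action on a thin tubular neighborhood of $C$, chosen so that $H_0$ is a union of fibers and the thimble is a union of radii.
The action lifts to the preimage of this neighborhood in $R\setminus C$.
Let $Y$ be the $3$-manifold of free orbits.

Take a simple closed curve in $C$ that crosses $\Gamma$ once and avoids $p$ and $H_0$.
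It gives a loop $\gamma\subset Y$, whose preimage is a rim torus $T$.
We orient $T$ so that its single intersection with $\sigma$ is positive.
It has square zero, misses $H$, $E$ and the $\delta_i$, and is sharp.

\begin{construction}\label{cn:reroute}
Let $V\cong D^2\times S^1\times[0,1]$ be the preimage of a solid cylinder in $Y$.
Suppose that our surfaces meet $V$ in $\beta\times[0,1]$, where $\beta\subset D^2\times S^1$ is a coherently oriented closed braid.
Suppose also that the side of the cylinder can be joined to a parallel copy of $\gamma$ by a band avoiding the images of the surfaces.
The band sum is a new solid cylinder with the same end discs, and it meets the image of $\sigma$ in one cross-section.
Trivialize the circle bundle over it, compatibly with $V$ at both ends, so that $\sigma$ is a constant section over that cross-section.
Replace $\beta\times[0,1]$ by its copy over the new cylinder.
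With the appropriate direction of travel, each strand of $\beta$ adds $T$ to the class of its surface and acquires one positive intersection with $\sigma$.
The genera and all other intersections are unchanged.
\end{construction}

We use this in two ways.
First, let $H'$ be a parallel copy of $H$ that meets $H$ in $d$ positive points and is still a union of fibers near $C$.
The construction applies to a piece of such a fiber, and can be repeated.

Second, fix $1\leq s<n$, and use the coordinates $w$ and $v=u/w^s$ along $\delta_s=\{w=0\}$. Let
\begin{align}
V:=\{|w|\leq\varrho_1,\ \varrho_2\leq|v|\leq2\varrho_2\},\qquad0<2\varrho_2<\varrho_1^\nu\ll1.
\end{align}
Here $E$ has the equation $v=w^{\nu-s}$.
It misses $V$ if $s\geq\nu$, and contributes $\nu-s$ positively oriented strands if $s<\nu$.
The side of $V$ lies in the region $|u|<|w|^\nu$, through which we can reach $\gamma$ without meeting the image of $E$.
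Construction \ref{cn:reroute} gives sharp surfaces in the classes
\begin{align}
E'=E+\max(\nu-s,0)\,T,\qquad\delta'_s=\delta_s+T,\qquad\delta_i'=\delta_i\quad(i\neq s).
\end{align}
All intersections among $H,H',E',\delta'_i,\sigma,T$ are transverse and positive.

\begin{lemma}\label{lm:criterion}
Let $j,l\geq0$, $m\geq1$ and $\theta\geq2$ be integers, and suppose that
\begin{align}\label{eq:A'}
A':=jh+[l;m_1,\dots,m_n]+m\sigma+m\theta T
\end{align}
has positive square. Suppose that the following hold for some $1\leq s<n$:
\begin{enumerate}
\item The indices with $c_i\neq0$ are $1,\dots,i_0$ for some $i_0\geq\max(s,\nu)$, and these $c_i$ are positive.
\item We have $m_i\geq m_{i+1}$ for $i\neq s$, and $m_s+m\geq m_{s+1}$.
\item We have $l-(m_1+\dots+m_\nu)+m\max(\nu-s,0)\geq0$.
\item The number $\kappa:=m_{s+1}+\dots+m_n$ satisfies $\kappa\leq m\theta$, with strict inequality if $l=0$.
\end{enumerate}
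Then $A'$ is represented by a sharp surface.
The same conclusion holds if $l$ and all $m_i$ vanish.
\end{lemma}
\begin{proof}
By \eqref{eq:ci}, we have $c_s+l\max(\nu-s,0)=\kappa$. Hence
\begin{align}
A'=jH+lE'+\sum c_i\delta_i'+m\sigma+(m\theta-\kappa)T,
\end{align}
with non-negative coefficients.
Conditions (2) and (3) give $A'\cdot\delta_i'\geq0$ and $A'\cdot E'\geq0$.
We also have $A'\cdot H=jd+l$, $A'\cdot\sigma=m(\theta-2)$ and $A'\cdot T=m$.
By (1), the support is connected unless $l=0$ and $j>0$.
In that case, we apply Construction \ref{cn:reroute} once to $H'$, and use the result, which meets $\sigma$, in place of one copy of $H$ and one copy of $T$.
Lemma \ref{lm:smoothing} now applies.
If $l$ and the $m_i$ vanish, the same argument works with $H,H',\sigma,T$ alone.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:pos}}

We use the degeneration (II) if $d=5$, and (I) otherwise.
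Write $M_A=\bZ h\oplus\bZ B$ and $A=ah+mB$, with $m\geq1$ and $0\leq b:=B\cdot h<d$.

Suppose first that $d=5$ and $\Delta(A)=5B^2-b^2=0$.
Then $b=B^2=0$ and $a\geq0$.
Since $T\cdot\sigma=1$, we may assume $B=T$ by Lemma \ref{lm:orbit}.
If $a=0$, we take a connected unramified $m$-fold cover of $T$ in its tubular neighborhood.
If $a>0$, we apply Construction \ref{cn:reroute} to $H'$ a total of $m$ times, add $(a-1)H$, and use Lemma \ref{lm:smoothing}.

Now suppose $\Delta(A)>0$, so that $A^2>0$.
Write $b\nu=b_0n+r$ with $0\leq r<n$.
Let $\xi:=[b;b_1,\dots,b_n]$, where $r$ of the $b_i$ equal $b_0+1$ and the others equal $b_0$, in an order to be chosen.
By \eqref{eq:h} and the relations following \eqref{eq:param},
\begin{align}
\xi\cdot h=b,\qquad\xi^2=\frac{b^2}{d}-\frac{r(n-r)}{n}.
\end{align}
Since $\xi^2\equiv db\equiv B^2\pmod2$, there is an integer $\theta$ such that $B':=\xi+\sigma+\theta T$ has square $B^2$.
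It satisfies
\begin{align}\label{eq:theta}
2\theta-2=\frac{\Delta(A)}{d}+\frac{r(n-r)}{n},
\end{align}
so $\theta\geq2$.
As $B'\cdot T=1$, Lemma \ref{lm:orbit} reduces the problem to the class $A':=ah+mB'$.

Write $A\cdot h=jd+l$ with $j\geq0$ and $0\leq l<d$.
Then $A'$ has the form \eqref{eq:A'}, where $n-r$ of the $m_i$ equal
\begin{align}\label{eq:m-}
m_-:=\frac{l\nu-mr}{n}\in\bZ,
\end{align}
the other $r$ equal $m_-+m$, and their order is at our disposal.
If $b=0$, then $l$ and all $m_i$ vanish, and we are done by Lemma \ref{lm:criterion}.

Let $b\neq0$, so that $r\neq0$.
We put the $m_i$ in non-decreasing order and take $s=n-r$.
For $1\leq i<n$, we have $m_1+\dots+m_i<il\nu/n\leq l\min(i,\nu)$, which gives condition (1).
Condition (2) holds with equalities, and the left-hand side of (3) is $l-\nu m_-\geq l/d$.
It remains to bound
\begin{align}
\kappa=r(m_-+m)=\frac{r\,(l\nu+m(n-r))}{n}.
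\end{align}
In case (I), we have $l\nu<n$, so $\kappa<mr(2n-r)/n\leq mn$.
The assumption $\Delta(A)\geq2d^3$ and \eqref{eq:theta} give $\theta>n$, and (4) follows.

In case (II), since $\theta\geq2$, condition (4) holds whenever
\begin{align}\label{eq:last}
2rl\leq m\,\bigl(10-r(5-r)\bigr).
\end{align}
As $l\leq4$, this is automatic for $m\geq6$.
By \eqref{eq:m-}, the number $l$ is determined by $2l\equiv mr\pmod5$.
Among the twenty pairs with $1\leq m\leq5$ and $1\leq r\leq4$, the inequality \eqref{eq:last} fails for exactly four.
For these we choose the order and $s$ as follows:
\[
\begin{array}{ccc|cccc}
r&m&l&(m_1,\dots,m_5)&s&(c_1,\dots,c_4)&\kappa\\ \hline
3&1&4&(2,2,2,1,1)&4&(2,4,2,1)&1\\
3&2&3&(2,2,2,0,0)&1&(1,2,0,0)&4\\
4&1&2&(1,1,1,1,0)&3&(1,2,1,0)&1\\
4&2&4&(2,2,2,2,0)&3&(2,4,2,0)&2
\end{array}
\]
Conditions (1), (2) and (4) are visible in the table, and the left-hand sides of (3) are $0,1,0,0$.
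This proves Theorem \ref{th:pos}.

\begin{example}
On the quintic, take $B$ with $B^2=B\cdot h=1$, and let $A=5B-h$.
Then $A\cdot h=0$ and $A^2=20$.
We have $r=2$, $\theta=2$, $s=3$, and $A$ is equivalent to
\begin{align}
2\delta'_1+4\delta'_2+6\delta'_3+3\delta'_4+5\sigma+4T.
\end{align}
The five spheres form a $D_5$ configuration, and $T$ is attached to $\sigma$.
This class has product $0$ with each sphere and $5$ with $T$.
Lemma \ref{lm:smoothing} gives a surface of genus $11$.
\end{example}

\section{Proofs of Theorems \ref{th:quintic} and \ref{th:general}}\label{sc:end}

Since $g(-A)=g(A)$, we may assume $A\cdot h\geq0$.
A sharp surface in the class $A$ then attains the bound \eqref{eq:adj}.
If $A$ is a positive multiple of $h$, a smooth complete intersection curve is sharp.
Otherwise, Theorems \ref{th:neg} and \ref{th:pos} provide a sharp surface for every value of $\Delta(A)$ when $d=5$, and for every value outside \eqref{eq:range} when $d\geq6$.

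Finally, each $M_A$ has a basis $h,B$ with $0\leq B\cdot h<d$, and $\Delta(A)=dB^2-(B\cdot h)^2$.
Only finitely many pairs $(B\cdot h,B^2)$ are compatible with \eqref{eq:range}.
By Lemma \ref{lm:orbit}, each pair gives at most one orbit.
This completes the proofs.

\end{document}
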